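# The regularity radius of Delone sets is linear in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baburin et al. proved that the regularity radius of Delone sets in $\mathbb R^d$ with covering radius $R$ is at least $2dR$. We prove that it is at most $(8d+3\sqrt d+4)R$, whatever the packing radius. This determines its order of growth and proves both the Weak and the Strong Conjecture of Dolbilin, Garber, Schulte and Senechal. We also show that the corresponding radius for sets with $m$ orbits has order $mdR$. Our lower bound for $m$ orbits contains the bound $2dR$ as the case $m=1$. A construction based on the Weyl group of type $F_4$ raises its leading constant from $2$ to $5/2$ as $m,d\to\infty$.

## 1. Introduction

Let $X\subset\mathbb R^d$ be a Delone set with packing radius $r$ and covering radius $R$. For $x\in X$ put $C_x(\sigma)=X\cap B(x,\sigma)$, where balls are closed. A *$\sigma$-equivalence* from $x$ to $x'$ is an isometry of $\mathbb R^d$ taking $x$ to $x'$ and $C_x(\sigma)$ onto $C_{x'}(\sigma)$. The $\sigma$-equivalences from $x$ to itself form the *cluster group* $S_x(\sigma)$. Let $N_X(\sigma)$ be the number of $\sigma$-equivalence classes of points of $X$.

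Let $\rho(d,m)$ be the infimum of the numbers $t$ such that every Delone set $X\subset\mathbb R^d$ with $N_X(tR)\le m$ has at most $m$ orbits under its symmetry group. Sets with one orbit are called *regular systems*. Thus $\rho(d,1)R$ is the supremum over $r$ of the regularity radius $\hat\rho_d(r,R)$.

### Previous results

* Baburin, Bouniaev, Dolbilin, Erokhovets, Garber, Krivovichev and Schulte [2] proved $\rho(d,1)\ge 2d$, using layered sets that they call Engel sets.
* It is known that $\rho(1,1)=2$, $\rho(2,1)=4$ and $\rho(3,1)\le10$; see [2, 5].
* In general dimension, Dolbilin, Lagarias and Senechal [7] proved $\hat\rho_d\le 2(d^2+1)\log_2(2R/r+2)\,R$, and $m$ times this bound for $m$ orbits. Their bound tends to infinity as $r\to0$.
* Dolbilin, Garber, Schulte and Senechal [6] conjectured the bounds $O(d^2\log d)R$ (the Weak Conjecture) and $O(d\log d)R$ (the Strong Conjecture), both independent of $r$. They proved the weak bound for special families of sets. Even the finiteness of $\rho(4,1)$ is posed there as an open problem.

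### New results

**Theorem A.** If all clusters of radius $(8d+3\sqrt d+4)R$ in a Delone set $X\subset\mathbb R^d$ are equivalent, then $X$ is a regular system. Hence
$$2d\le\rho(d,1)\le 8d+3\sqrt d+4 .$$

For example, $\hat\rho_4\le42R$. Theorem A is the case $m=1$ of the next two theorems, apart from the known lower bound for $d=1$.

**Theorem B.** Let $d,m\ge1$ and
$$t=2m(4d-1)+(2m-1)(3\sqrt d+6).$$
Every Delone set $X\subset\mathbb R^d$ with $N_X(tR)\le m$ has at most $m$ orbits.

**Theorem C.**

1. For $d\ge2$ and $m\ge1$ we have $\rho(d,m)\ge 2m(d-1)+2$.
2. For $d\ge5$ and $m\ge5$ we have $\rho(d,m)\ge 5(2m-7)\lfloor (d-1)/4\rfloor$.

Both bounds are witnessed by sets with infinitely many orbits.

So $\rho(d,m)=\Theta(md)$ for $d\ge2$, with absolute constants. Part 1 of Theorem C is a direct extension of the Engel construction. Part 2 is stronger for every $m\ge18$ once $d$ is large. For $m=1$ we do not raise the constant $2$ of [2]; we show that it is optimal up to a factor $4+o(1)$.

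The upper bound has two ingredients. Section 2 shows that cluster groups of radius of order $m\sqrt d\,R$ contain no nontrivial element close to the identity. Section 3 shows that subgroup chains in such groups have length at most $4d-2$. Only Section 3 uses the classification of finite simple groups, and the Weak Conjecture follows without it (Section 4).

We use two standard facts [4, 6].

* **(F1)** Any two points of $X$ are joined by a chain in $X$ with steps of length at most $2R$.
* **(F2)** The cluster $C_x(2R)$ affinely spans $\mathbb R^d$. Hence $S_x(\sigma)$ is finite for $\sigma\ge2R$.

## 2. Excluding small rotations

Call an isometry *small* if its linear part $A$ satisfies $\|A-I\|\le 2/5$ in the operator norm. Conjugation by isometries preserves smallness.

The next lemma is a local version of the commutator argument of Bieberbach and Frobenius. The point is that the whole infinite iteration uses up only a bounded amount of radius, independently of $r$.

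**Lemma 1.** Let $x,y\in X$ and $L\ge\frac53|x-y|+2R$. If $g\in S_x(L)$ and $h\in S_y(L)$ are small, then $gh=hg$.

*Proof.* Define
$$h_0=h,\qquad y_0=y,\qquad h_{k+1}=h_kgh_k^{-1},\qquad y_{k+1}=h_k(x).$$
Each $h_k$ is small and fixes $y_k$. Let $A$ and $B_k$ be the linear parts of $g$ and $h_k$, and put $t_k=|y_k-x|$. Then
$$t_{k+1}=|(B_k-I)(x-y_k)|\le\tfrac25t_k .$$
So $\sum t_k\le\frac53t_0$, and the numbers $L_k=L-\sum_{j<k}t_j$ are all at least $2R$.

We claim that $y_k\in X$ and $h_k\in S_{y_k}(L_k)$ for all $k$. This holds for $k=0$. Suppose it holds for $k$. Since $B(x,L_{k+1})\subset B(y_k,L_k)$, the point $y_{k+1}$ lies in $X$ and $h_k$ is an $L_{k+1}$-equivalence from $x$ to $y_{k+1}$. Conjugating $g\in S_x(L_{k+1})$ by $h_k$ gives the claim for $k+1$.

Next,
$$\|B_{k+1}-A\|=\|B_kA-AB_k\|=\|(B_k-A)(A-I)-(A-I)(B_k-A)\|\le\tfrac45\|B_k-A\|,$$
so $B_k\to A$. As $X$ is discrete and $t_k\to0$, we have $y_k=x$ for large $k$. Then $h_k$ lies in the finite group $S_x(2R)$. Therefore $h_k=g$ for all large $k$.

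It remains to show that $h_{k+1}=g$ implies $h_k=g$ whenever $k\ge1$. This gives $h_1=g$, which is the assertion.

Suppose $h_{k+1}=g$, so that $h_k$ commutes with $g$. The commuting orthogonal matrices $A$ and $B_k=B_{k-1}AB_{k-1}^{-1}$ have a common orthonormal eigenbasis in $\mathbb C^d$. Let $v$ be a member of it, with $Av=\alpha v$ and $B_kv=\beta v$. Then $B_{k-1}^{-1}v$ is a $\beta$-eigenvector of $A$. If $\alpha\ne\beta$, it is orthogonal to $v$, so $|B_{k-1}^{-1}v-v|=\sqrt2$. This contradicts smallness. Hence $B_k=A$.

Finally, $g$ fixes $x$ and preserves the nonempty affine subspace of fixed points of $h_k$. It therefore fixes the point of that subspace nearest to $x$. So $g$ and $h_k$ have the same linear part and a common fixed point, and they are equal. ∎

**Lemma 2.** Let $D\ge R$, and let $Y\subset X$ meet every ball of radius $D$. If $L\ge(3\sqrt d+6)D$, then for some $y\in Y$ the identity is the only small element of $S_y(L)$.

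*Proof.* Suppose that each $y\in Y$ has a small element $g_y\ne\mathrm{id}$ in $S_y(L)$. Put $M=(0.9\sqrt d+1)D$. Since $\frac53\cdot2M+2R\le L$, Lemma 1 shows that the $g_y$ with $|y|\le M$ commute pairwise. There are finitely many of them, and each has finite order by (F2). So they generate a finite abelian group, which fixes some point $c$.

The linear action of this group splits $\mathbb R^d$ orthogonally into lines, on which it acts by $\pm1$, and planes $E_1,\dots,E_k$, on which it acts by rotations. Here $k\le d/2$. Each generator $g_y$ is small, so it acts trivially on the lines. Let $\pi_j$ be the orthogonal projection onto $E_j$.

Choose $z_j\in E_j$ with $|z_j|=\frac54D$ and $\langle z_j,c\rangle\le0$, and put $z=\sum z_j$. Then
$$|\pi_j(z-c)|\ge\tfrac54D\ \text{ for all } j,\qquad |z|\le\tfrac54\sqrt{d/2}\,D\le0.9\sqrt d\,D .$$
Take $y\in Y$ with $|y-z|\le D$. Then $|y|\le M$, and $\pi_j(y-c)\ne0$ for every $j$. The linear part of $g_y$ fixes $y-c$, so it fixes a nonzero vector in every $E_j$. A plane rotation with a nonzero fixed vector is trivial. Thus $g_y=\mathrm{id}$, a contradiction. ∎

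## 3. Subgroup chains

For a finite group $G$, let $\ell(G)$ be the largest number of strict inclusions in a chain of subgroups. Let $\Omega(a)$ count the prime factors of $a$ with multiplicity. The function $\ell$ is monotone on subgroups, and
$$\ell(G)\le\Omega(|G|)\le\log_2|G|,\qquad \ell(G)\le\ell(K)+\ell(G/K)\quad\text{for }K\trianglelefteq G .$$

**Proposition 3.** If a finite group $G\le O(d)$ has no small element other than the identity, then $\ell(G)\le4d-2$.

A finite group $H\le GL_n(\mathbb C)$ is *primitive* if there is no direct decomposition of $\mathbb C^n$ into two or more nonzero subspaces permuted by $H$. Such a group is irreducible, so its centre $Z(H)$ consists of scalars. For a nonabelian finite simple group $T$, let $e(T)$ be the least degree of a nontrivial complex projective representation. We quote four results.

**(G1)** (Babai [1].) $\ell(\mathrm{Sym}_b)\le2b-3$ for $b\ge2$. Hence $\ell(\mathrm{Sym}_b)\le 2b-2$ for all $b\ge1$.

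**(G2)** (Collins [3].) If $H\le GL_n(\mathbb C)$ is finite and primitive and $n\ge2$, then $|H:Z(H)|\le(n+1)!$, except that the following bounds apply for these values of $n$.

| $n$ | 2 | 3 | 4, 5 | 6 | 7 | 8 | 9 | 12 |
|---|---|---|---|---|---|---|---|---|
| bound | 60 | 360 | 25920 | 6531840 | 1451520 | 348364800 | 4199040 | 448345497600 |

Direct comparison gives
$$|H:Z(H)|<15\cdot2^{4n-5}\qquad(2\le n\le24).\tag{1}$$
For the factorials it suffices to check $n=10$ and $n=24$, by log-convexity.

**(G3)** $|\mathrm{Out}(T)|\le\log_2|T|$. This follows from the known orders of these groups [8, §5.1] and was recorded by Kohl [9].

**(G4)** (Landazuri and Seitz [10]; see [8, §5.3].) Apart from finitely many exceptions, all of order less than $2^{87}$, the following weakened bounds hold for $T$ of Lie type with field parameter $q$. If $T$ is classical and its ambient algebraic group has rank $k$, then
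$$e(T)\ge(q^k-1)/2,\qquad |T|\le q^{k(2k+1)}.$$
If $T$ is exceptional, then $e(T)\ge q^a$ and $|T|\le q^b$, with $a,b$ as follows.

| type | ${}^2B_2$ | ${}^2G_2$ | $G_2$ | ${}^3D_4$ | ${}^2F_4$ | $F_4$ | $E_6,{}^2E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|---|
| $a$ | 1 | 1 | 2 | 4 | 4 | 7 | 10 | 16 | 28 |
| $b$ | 5 | 7 | 14 | 28 | 26 | 52 | 78 | 133 | 248 |

In particular, $|T|\le e(T)^9$ for the exceptional types.

We also use the standard data for the other simple groups [8, Ch. 5]. For $k\ge9$ we have $e(\mathrm{Alt}_k)\ge k-2$. All sporadic groups have order less than $2^{87}$, except the Baby Monster and the Monster. These two have order less than $2^{180}$ and $e(T)\ge4371$.

By Burnside's $p^aq^b$ theorem, the order $a$ of a nonsolvable group has at least three distinct prime factors, so $a\ge15\cdot2^{\Omega(a)-2}$. Combining this with (1) gives
$$\ell(H/Z(H))\le4(n-1)\quad\text{if $H$ is primitive and nonsolvable and } n\le24.\tag{2}$$

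**Lemma 4.** Let $T$ be a nonabelian finite simple group, $e=e(T)$ and $E=\max(e,25)$. Then

(a) $\ell(\mathrm{Aut}\,T)\le4(E-1)$;

(b) $\ell(\mathrm{Aut}\,T)+2\le5e$.

*Proof.* (a) For $T=\mathrm{Alt}_k$ with $k\ge9$, (G1) gives $\ell(\mathrm{Aut}\,T)\le2k-2\le2e+2$, which suffices.

For every other $T$ we claim that $\log_2|T|\le3.5E$. This is clear if $|T|<2^{87}$, and it is clear for the two largest sporadic groups. In the remaining cases (G4) applies. Put $\tau=\log_2(2E+1)>5$. In the classical case $k\le k\log_2q\le\tau$, so $\log_2|T|\le\tau(2\tau+1)$. In the exceptional case $\log_2|T|\le9\tau\le\tau(2\tau+1)$. At $E=25$ we have $\tau(2\tau+1)<71$, and $\tau(2\tau+1)/E$ decreases for $E\ge25$. This proves the claim.

By (G3), and since $E\ge 25$,
$$\ell(\mathrm{Aut}\,T)\le3.5E+\log_2(3.5E)\le4(E-1).$$

(b) For $e\ge25$ this follows from (a), so let $e\le24$. A projective representation of degree $e$ gives an irreducible quasisimple group $Q\le GL_e(\mathbb C)$ with $Q/Z(Q)\cong T$.

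This group is primitive. Otherwise it would permute $b$ subspaces transitively, with $2\le b\le e$. The deleted permutation module would then give a nontrivial projective representation of $T$ of degree less than $e$.

So (1) and (2) give $|T|<2^{4e}$ and $\ell(T)\le4e-4$. By (G3),
$$\ell(\mathrm{Aut}\,T)+2\le4e-2+\log_2(4e)\le5e.\qquad∎$$

**Lemma 5.** If $H\le GL_n(\mathbb C)$ is finite and primitive, then $\ell(H/Z(H))\le4(n-1)$.

*Proof.* We first recall the standard structure of primitive groups (compare [3]). By Clifford's theorem, every normal subgroup of $H$ acts homogeneously. In particular, abelian normal subgroups are scalar.

By P. Hall's theorem on groups of symplectic type, each noncentral $P=O_p(H)$ is then a central product of its cyclic centre and an extraspecial group of order $p^{2k+1}$, for some $k=k_p\ge1$. The commutator makes $V_p=P/Z(P)$ a symplectic space of dimension $2k$ over $\mathbb F_p$. Faithful irreducible representations of $P$ have degree $q_p=p^k$. An automorphism of $P$ that is trivial on $Z(P)$ and on $V_p$ is inner.

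Let $T_1,\dots,T_s$ be the simple quotients of the components of $H$. The generalized Fitting subgroup $F^*(H)$ is the central product of $Z(H)$, the groups $P$ and the components. It acts homogeneously, so its irreducible constituent is faithful. That constituent is a tensor product of representations of the factors, whence
$$\prod_pq_p\cdot\prod_{j=1}^se(T_j)\le n.\tag{3}$$

The Fitting subgroup satisfies $F(H)/Z(H)\cong\prod V_p$. An element of $H$ acting trivially on all the $V_p$ and on $\prod T_j$ induces an inner automorphism of $F(H)$ and centralizes the components. Since $C_H(F^*(H))=Z(H)$, this element lies in $F(H)$. Therefore $H/F(H)$ embeds in $\prod_p\mathrm{Sp}(V_p)\times\mathrm{Aut}(\prod_jT_j)$. It follows that
$$\ell(H/Z(H))\le\sum_p\Omega\big(q_p^2\,|\mathrm{Sp}(V_p)|\big)+\sum_{j=1}^s\ell(\mathrm{Aut}\,T_j)+\ell(\mathrm{Sym}_s).\tag{4}$$

For every prime power $q=p^k$ we have
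$$\Omega\big(q^2\,|\mathrm{Sp}_{2k}(p)|\big)\le4(q-1).\tag{5}$$
Indeed, for $q=2,3,4,5,7$ the numbers in question are $24,\ 216,\ 11520,\ 3000,\ 16464$, with $4,6,11,7,8$ prime factors. For $q\ge8$ put $u=\log_2q\ge3$. Since $q^2|\mathrm{Sp}_{2k}(p)|\le q^{2k+3}$, the left side of (5) is at most $(2u+3)u\le4(2^u-1)$.

If $s=0$, then (3), (4) and (5) give $\ell(H/Z(H))\le\sum4(q_p-1)\le4(n-1)$. If $s\ge1$ and $n\le24$, use (2). So assume $s\ge1$ and $n\ge25$.

If (3) has just one factor, the result follows from (4) and Lemma 4(a). Otherwise let its factors be $f_1,\dots,f_w$, where $w\ge2$ and each $f_i\ge2$. Put $f=f_2\cdots f_w$. Since $(f_1-2)(f-2)\ge0$, we have $\sum f_i\le f_1+f\le2+n/2$. By (4), (5), (G1) and Lemma 4(b),
$$\ell(H/Z(H))\le5\sum f_i\le10+\tfrac52n\le4(n-1).\qquad∎$$

*Proof of Proposition 3.* Choose a decomposition $\mathbb C^d=U_1\oplus\dots\oplus U_b$ into nonzero subspaces permuted by $G$, with $b$ as large as possible. The stabilizer of $U_i$ induces a primitive group $H_i$ on $U_i$. Otherwise a decomposition of $U_i$ could be transported along its $G$-orbit, increasing $b$.

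Let $K$ be the kernel of the permutation action on the $U_i$. Let $A\trianglelefteq K$ consist of the elements acting as a scalar on every $U_i$. By (G1),
$$\ell(G/K)\le2b-2.$$
The group $K/A$ embeds in $\prod H_i/Z(H_i)$, so Lemma 5 gives
$$\ell(K/A)\le\sum_i4(\dim U_i-1)=4d-4b.$$

The abelian group $A$ has at most $b$ distinct characters on $\mathbb C^d$. Because $A$ consists of real matrices, these form $u$ real characters and $v$ complex conjugate pairs, with $u+2v\le b$. Choose one character from each pair, and cut the unit circle into $16$ equal half-open arcs. To each $a\in A$ assign its values on the real characters, together with the arcs containing its values on the chosen characters.

If $a$ and $a'$ receive the same data, all eigenvalues of $a^{-1}a'$ lie within $\pi/8<2/5$ of $1$. Then $a^{-1}a'$ is small, so $a=a'$. Hence $|A|\le2^u16^v\le4^b$, and $\ell(A)\le2b$.

Adding the three bounds gives $\ell(G)\le4d-2$. ∎

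## 4. Proof of Theorem B

We insert the preceding results into the stabilization argument of [4, 7]. Put
$$D=(2m-1)R,\qquad J=m(4d-1),\qquad \sigma_j=(3\sqrt d+6)D+2jR\quad(0\le j\le J).$$
The hypothesis is $N_X(\sigma_J)\le m$. The function $N_X$ is nondecreasing, so $N_X(\sigma_j)<N_X(\sigma_{j+1})$ holds for at most $m-1$ indices $j<J$. Let $j_0$ be the first index at which equality holds.

**Step 1: $\ell(S_x(\sigma_{j_0}))\le4d-2$ for every $x\in X$.**

Call the $\sigma_{j_0}$-equivalence classes *types*. Two points of the same type are also $(\sigma_{j_0}+2R)$-equivalent. Hence the set of types occurring within distance $2R$ of a point depends only on the type of that point.

This defines a graph on at most $m$ types, which is connected by (F1). So from any point of $X$, every type can be reached in at most $m-1$ steps of length at most $2R$. Every type therefore meets every ball of radius $D$.

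By Lemma 2, each type contains a point whose $\sigma_{j_0}$-cluster group has no nontrivial small element. The cluster groups of points of one type are conjugate, so this holds at every point. Proposition 3 completes the step.

**Step 2: a stable radius.**

Choose representatives $x_1,\dots,x_k$ of the $\sigma_J$-equivalence classes, where $k\le m$. By Step 1, at most $m(4d-2)$ indices $j\ge j_0$ have $S_{x_i}(\sigma_j)\ne S_{x_i}(\sigma_{j+1})$ for some $i$. At most $m-1$ indices have $N_X(\sigma_j)\ne N_X(\sigma_{j+1})$, and these include all $j<j_0$.

Since $m(4d-2)+m-1<J$, some $\sigma=\sigma_j$ with $j<J$ satisfies
$$N_X(\sigma)=N_X(\sigma+2R),\qquad S_x(\sigma)=S_x(\sigma+2R)$$
for $x=x_1,\dots,x_k$. By conjugation the second equality holds for all $x\in X$.

**Step 3: propagation.**

Let $g$ be a $\sigma$-equivalence from $x$ to $x'$. By the first equality there is a $(\sigma+2R)$-equivalence $h$ from $x$ to $x'$. Then $h^{-1}g\in S_x(\sigma)=S_x(\sigma+2R)$, so $g$ is itself a $(\sigma+2R)$-equivalence.

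Consequently, for every $y\in C_x(2R)$ we have $g(y)\in X$, and $g$ is a $\sigma$-equivalence from $y$ to $g(y)$. Iterating along the chains of (F1) gives $g(X)\subset X$. The same argument applies to $g^{-1}$, so $g$ is a symmetry of $X$. Thus $X$ has at most $N_X(\sigma)\le m$ orbits. ∎

**Remark (without the classification).** In a group $G$ as in Proposition 3, the operator-norm balls of radius $1/5$ about the elements are disjoint and lie in the ball of radius $6/5$. Comparing volumes gives $|G|\le6^{d^2}$. Using this in place of Proposition 3 gives $\rho(d,1)=O(d^2)$ by elementary means, which already proves the Weak Conjecture.

**Remark (drops of symmetry).** The paper [6] also asks for bounds on $D_d$, the largest number of strict inclusions in $S_x(2R)\supseteq S_x(4R)\supseteq\cdots$ over regular systems in $\mathbb R^d$. It notes that $D_d\ge d-2$. Lemma 2 with $Y=X$ and Proposition 3 give $D_d\le4d+\frac32\sqrt d+1$. So $D_d=\Theta(d)$.

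## 5. Proof of Theorem C

Put $n=d-1$. Let $\Lambda\subset\mathbb R^n$ be a lattice, and let $(L_j)_{j\in\mathbb Z}$ be nonempty unions of cosets of $\Lambda$ in $\frac1{12}\Lambda$. We call the $L_j$ *layers*.

For $x\in L_j$, the *$k$-view* from $(x,j)$ is the sequence $(L_{j+i}-x)_{-k\le i\le k}$. Two views are *alike* if one is obtained from the other by applying a single orthogonal map to all terms and possibly reversing their order.

**Lemma 6.** Suppose that

(i) there are at most $m$ likeness classes of $k$-views;

(ii) there are no $q\ge1$ and $v\in\mathbb R^n$ with $L_{j+q}=L_j+v$ for all $j$.

Then for every $t<2k+2$ there is a Delone set $X\subset\mathbb R^d$ with infinitely many orbits and $N_X(tR)\le m$. In particular, $\rho(d,m)\ge2k+2$.

*Proof.* For $\eta>0$ let $X=\bigcup_j(\eta L_j)\times\{2j\}$. This is a Delone set with $R\le\sqrt{1+\eta^2\mu^2}$, where $\mu$ is the covering radius of $\Lambda$. For small $\eta$ we have $tR<2k+2$. A $tR$-cluster centred in layer $j$ then meets only the layers $j-k,\dots,j+k$, so (i) gives $N_X(tR)\le m$.

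If $X$ had finitely many orbits, its symmetry group would be discrete and cocompact. By Bieberbach's theorem it would contain a translation with nonzero last coordinate, contrary to (ii). ∎

### Part 1: Engel sets with repeated layers

For $m=1$ this is the construction of [2]. Let $\Lambda=\mathbb Z^n$, and index its standard basis $e_i$ modulo $n$. Choose a nonperiodic sequence of signs $(\varepsilon_i)_{i\in\mathbb Z}$ and put
$$v_0=0,\qquad v_i-v_{i-1}=\tfrac14\varepsilon_ie_i,\qquad L_j=\mathbb Z^n+v_{\lfloor j/(2m)\rfloor},\qquad k=mn .$$

Among the $2mn$ steps between consecutive terms of a $k$-view, exactly $n$ are nonzero shifts, one along each coordinate axis. Their positions depend only on $j$ modulo $2m$. Two views with shifts in the same positions are related by a signed permutation of coordinates. Reversal changes the positions for $j$ into those for $-1-j$. So there are at most $m$ likeness classes.

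If (ii) failed, the sequence of shifts modulo $\mathbb Z^n$ would be periodic, and so would $(\varepsilon_i)$. Lemma 6 now gives $\rho(d,m)\ge2mn+2$.

### Part 2: five steps in four dimensions

In Part 1 each horizontal dimension accommodates one shift in a view. We now fit five nontrivial steps into each block of four dimensions.

Let $\Delta=\{z\in\mathbb Z^4:\sum z_i\text{ is even}\}$ be the root lattice of type $D_4$. Its orthogonal automorphism group $W$ is the Weyl group of type $F_4$, of order $1152$. By Minkowski's lemma, $W$ acts faithfully on $\Delta/3\Delta\cong\mathbb F_3^4$.

The form $\sum z_i^2$ on this space is nondegenerate with square discriminant. It is therefore isometric to the determinant form on $M_2(\mathbb F_3)=\mathbb F_3^2\otimes\mathbb F_3^2$. Its totally isotropic planes form two families of four:
$$u\otimes\mathbb F_3^2\qquad\text{and}\qquad\mathbb F_3^2\otimes u,$$
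where $u$ runs over the lines of $\mathbb F_3^2$. Two distinct planes lie in different families exactly when they intersect nontrivially. A *path* is a sequence of distinct such planes alternating between the families. The group $W$ acts on paths.

**Lemma 7.** For each $s\le5$, the group $W$ is transitive on paths with $s$ terms.

*Proof.* Shorter paths extend to five-term paths, so take $s=5$. There are $8\cdot4\cdot3\cdot3\cdot2=576$ such paths.

Consider one with three planes of the form $u\otimes\mathbb F_3^2$. A linear map preserving these three planes has the form $I\otimes B$. If it also preserves the other two planes, then $B$ is diagonalizable over $\mathbb F_3$. If it preserves the quadratic form, then $\det B=1$. Together these conditions force $B=\pm I$. The stabilizer in $W$ thus has order at most $2$, so the orbit has at least $576$ elements. ∎

Choose a nonperiodic sequence $(\omega_a)_{a\in\mathbb Z}$ of planes in which any five consecutive terms form a path. Such a sequence exists: there are two choices for each successive term in either direction, giving uncountably many sequences.

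For a plane $\omega$ put
$$Y(\omega)=\{z/3:\ z\in\Delta,\ z+3\Delta\in\omega\setminus\{0\}\}.$$
This set consists of eight cosets of $\Delta$, forming four pairs under $-I$.

Let
$$b=\lfloor n/4\rfloor,\qquad p=2m-7\ge3,\qquad \Lambda=\Delta^b\oplus\mathbb Z^{n-4b},\qquad k=\lfloor(5bp-1)/2\rfloor .$$
Number the copies of $\Delta$, called *blocks*, by $0,\dots,b-1$. Define the layers as follows.

* If $p\nmid j$, let $L_j=\Lambda$. These layers are *ordinary*.
* If $j=p(ab+c)$ with $0\le c<b$, obtain $L_j$ from $\Lambda$ by replacing block $c$ with $Y(\omega_a)$. These layers are *special*.

*Condition (i).* Consider the window $(L_{j+i})_{|i|\le k}$. Two special layers use the same block exactly when their indices are congruent modulo $bp$. Since $2k+1\le5bp$, each block is used at most five times in the window, and the planes used in it form a path.

If $j'\equiv j\pmod p$, the windows at $j$ and $j'$ have their special layers in the same positions. A permutation of the blocks makes the blocks used at corresponding positions agree. By Lemma 7, an element of $W^b$ then takes one window to the other. If $j'\equiv-j\pmod p$, the same argument applies after reversing one window, because a reversed path is a path.

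Hence the set of likeness classes of views from layer $j$ depends only on $\pm j$ modulo $p$. The group generated by $-I$ and the translations of $\Lambda$ preserves every layer. It has one orbit on an ordinary layer and four orbits on a special layer. So the number of likeness classes is at most
$$\frac{p-1}2+4=m .$$

*Condition (ii).* Suppose $L_{j+q}=L_j+v$ for all $j$. Translation preserves the number of $\Lambda$-cosets in a layer, so ordinary layers go to ordinary layers. Hence $v\in\Lambda$ and $L_{j+q}=L_j$ for all $j$. Then $L_{j+bpq}=L_j$, which gives $\omega_{a+q}=\omega_a$ for all $a$. This contradicts the choice of the sequence.

Lemma 6 now gives
$$\rho(d,m)\ge2k+2\ge5bp=5(2m-7)\lfloor(d-1)/4\rfloor.\qquad∎$$
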